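\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\PP}{{\mathbb{P}}}
\newcommand{\NN}{{\mathfrak{N}}}
\newcommand{\Alg}{{\mathfrak{A}}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem*{spec}{Theorem 1$'$}
\newtheorem*{cor}{Corollary}

\begin{document}

\title{Realizing group actions by real algebraic sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The equivariant Nash conjecture of Dovermann and Masuda predicts that every closed smooth manifold with an action of a compact Lie group is equivariantly diffeomorphic to a nonsingular real algebraic set in a representation. We prove the conjecture in dimensions at most $3$ and disprove it in every dimension at least $4$. The counterexamples are actions of a group of order $32$.
\end{abstract}

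\maketitle

\section{Introduction}

In $1952$ Nash \cite{Nash} proved that every closed connected smooth manifold is diffeomorphic to a component of a real algebraic set, and asked whether the other components can be avoided. Tognoli \cite{Tognoli} showed that they can: it suffices to solve the problem up to cobordism, and the unoriented cobordism ring has algebraic generators. Suppose now that a compact Lie group $G$ acts smoothly on the manifold. Can the action be made algebraic as well?

\par
{\sc Definition:} An \emph{algebraic $G$-manifold} of dimension $n$ is a compact invariant real algebraic subset $X$ of an orthogonal representation $\Omega$ of $G$ that is nonsingular of dimension $n$. Nonsingularity means that the Zariski closure of $X$ in $\Omega\otimes\C$ is smooth of dimension $n$ at every point of $X$.

\par
{\sc Definition:} A closed smooth $G$-manifold is \emph{realizable} if it is equivariantly diffeomorphic to an algebraic $G$-manifold. It is \emph{realizable up to cobordism} if it is equivariantly cobordant to one. Cobordisms are unoriented and may have arbitrary isotropy groups.
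\par

Dovermann and Masuda \cite{DM} conjectured that every closed smooth $G$-manifold is realizable. This is known as the equivariant Nash conjecture, or the algebraic realization conjecture. They extended Tognoli's reduction to all compact Lie groups (see also \cite{DMS}):
\begin{equation}\label{eq:DM}
\text{\emph{a closed $G$-manifold that is realizable up to cobordism is realizable.}}
\end{equation}
The conjecture has been verified for semifree actions and for products of a group of odd order with an elementary abelian $2$-group \cite{DM,DMS}. Further known cases include the finite groups with cyclic Sylow $2$-subgroup, $A_4$ and $A_5$ (see \cite{DFG} and its references). In low dimensions it is known for surfaces \cite{KM} and for actions of finite abelian groups on orientable $3$-manifolds \cite{CS}. To our knowledge the general case has remained open.

We work up to cobordism, as Grant, Sz\H ucs and Terpai \cite{GST} did for Steenrod's problem. By a theorem of Conner and Floyd, realizability up to cobordism is decided in the mod $2$ homology of a classifying space. A surjection in homology therefore gives a positive result, and a class outside the image gives a negative one. Here the first alternative yields a reduction to $2$-groups (Lemma \ref{lem:sylow}). The second occurs in $H_2(BG;\Z_2)$: the coverings of surfaces that arise from certain fixed point data of algebraic actions represent only sums of tori and Klein bottles (Lemma \ref{lem:tori}).

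Classes in $H_2(BG)$ that are not sums of tori go back to Bogomolov's work on Noether's problem \cite{Bogomolov}. In \cite{Samperton,ASSU} they obstruct the extension of free actions on surfaces to $3$-manifolds, and the step of drilling a link out of a $3$-manifold is borrowed from there. An unoriented version involving Klein bottles appears in \cite{COS}.

The outcome is that the equivariant Nash conjecture is true in dimension $n$ if $n\leq 3$ (Theorem \ref{thm:low}) and false if $n\geq 4$ (Theorem \ref{thm:counter}). The counterexamples do not depend on Section \ref{sec:low} or on \eqref{eq:DM}.

\section{Realization in dimensions at most three}\label{sec:low}

\begin{thm}\label{thm:low}
For any compact Lie group $G$, every closed smooth $G$-manifold of dimension at most $3$ is realizable.
\end{thm}

All homology and cohomology is taken with coefficients in $\Z_2$. We write $\PP(\nu)$ for the projectivization of a real vector bundle or representation $\nu$, and $1$ for the trivial line. Let $\NN_n^G$ be the cobordism group of closed $n$-dimensional $G$-manifolds, and let $\Alg_n^G\subset\NN_n^G$ consist of the classes of algebraic $G$-manifolds.

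We use three elementary constructions.
\begin{enumerate}
\item[(i)] Disjoint unions of algebraic $G$-manifolds of the same dimension are realizable, so $\Alg_n^G$ is a subgroup. If $K\subset G$ is a closed subgroup of finite index and $X\subset\Omega$ is an algebraic $K$-manifold, then $G\times_KX$ is realized by the union of the translates of $X\times\{1\}$ in the representation induced from $\Omega\oplus\R$.
\item[(ii)] Identifying a line with the orthogonal projection onto it makes $\PP(\Omega)$ an algebraic $G$-manifold in $\operatorname{End}(\Omega)$, see \cite[Section 3.4]{BCR}.
\item[(iii)] A closed $G$-manifold with an invariant homogeneous Riemannian metric is realizable. Indeed, it is an orbit in a representation of its compact isometry group. Such an orbit is algebraic because invariant polynomials separate orbits, and it is nonsingular by homogeneity.
\end{enumerate}

By \eqref{eq:DM}, Theorem \ref{thm:low} is equivalent to the following statement.

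\begin{spec}
For any compact Lie group $G$ and any $n\leq3$ we have $\Alg_n^G=\NN_n^G$.
\end{spec}

The proof simplifies the action by blowing up, in the manner of Wasserman \cite{Wasserman}. The first lemma takes care of the error terms.

\begin{lem}\label{lem:circle}
If $\nu$ is a $G$-vector bundle over a closed $G$-manifold $C$ of dimension at most $1$, then $\PP(\nu)$ is realizable.
\end{lem}

\begin{proof}
By (i) and (ii) we may assume that $C=\R/\Z$ and that $G$ acts on it isometrically. Let $\hat G$ be the group of pairs consisting of an element of $G$ and a lift of its action to $\R$. An element $g\in\hat G$ acts by $s\mapsto\varepsilon(g)s+d(g)$ with $\varepsilon(g)=\pm1$. The kernel of $\hat G\to G$ is generated by the unit translation $\tau$, and $g\tau g^{-1}=\tau^{\varepsilon(g)}$.

Choose an invariant metric and an invariant metric connection on $\nu$. Parallel transport identifies the pullback of $\nu$ to $\R$ with $\R\times V$, where $\hat G$ acts on $V$ by an orthogonal representation $\rho$. Let $A$ be the operator that vanishes on the $(-1)$-eigenspace of $\rho(\tau)$ and equals the principal logarithm of $\rho(\tau)$ on the orthogonal complement. Then $\rho(g)A\rho(g)^{-1}=\varepsilon(g)A$. In the new fibre coordinate $w=e^{-sA}v$ the element $g$ acts by
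$$
\rho'(g)=e^{-(\varepsilon(g)s+d(g))A}\rho(g)e^{sA}=e^{-d(g)A}\rho(g).
$$
This does not depend on $s$, so $\rho'$ is a representation. Moreover $\rho'(\tau)^2=1$, and the $(\pm1)$-eigenspaces $V_\pm$ of $\rho'(\tau)$ are subrepresentations.

Let $\hat G$ act orthogonally on $\R^2$ so that $u(s)=(\cos\pi s,\sin\pi s)$ is equivariant. Then $\tau$ acts on $\R^2$ by $-1$, so $\operatorname{End}(\R^2)$ and $E=V_+\oplus(\R^2\otimes V_-)$ are representations of $G$. The map
$$
(s,w_++w_-)\mapsto\big(\R u(s),\ w_++u(s)\otimes w_-\big)
$$
identifies $\nu$ with a subbundle of $\PP(\R^2)\times E$. It therefore identifies $\PP(\nu)$ with
$$
\{(\ell,\ell')\in\PP(\R^2)\times\PP(E):\ \ell'\subset V_+\oplus(\ell\otimes V_-)\}.
$$
This algebraic set is a Zariski locally trivial projective bundle over $\PP(\R^2)$, hence nonsingular.
\end{proof}

\begin{lem}\label{lem:blow}
Let $M$ be a closed connected $G$-manifold of dimension $n\in\{2,3\}$.
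\begin{enumerate}
\item[(a)] Blowing up a closed invariant submanifold of dimension at most $1$ does not change the class of $M$ in $\NN_n^G/\Alg_n^G$.
\item[(b)] If a nontrivial smooth involution $z$ of $M$ commutes with $G$, then $[M]\in\Alg_n^G$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $\nu$ be the normal bundle of the submanifold. The sphere bundle $S(\nu)$ bounds three $G$-manifolds: the disc bundle $D(\nu)$, the closure of its complement in $M$, and the disc bundle of the tautological line bundle over $\PP(\nu)$. Their pairwise unions are $M$, the blow-up and $\PP(\nu\oplus1)$, so these three add up to zero in $\NN_n^G$. Now apply Lemma \ref{lem:circle}.

(b) By (a) we may blow up the fixed components of $z$ of codimension at least $2$. After that the fixed set of $z$ is a possibly empty hypersurface. The involution $(z,-1)$ of $M\times[-1,1]$ then has a fixed set of codimension $2$. Squaring identifies $\C/\{\pm1\}$ with $\C$, compatibly with a homomorphism $O(2)\to O(2)$. Hence the quotient of $M\times[-1,1]$ is a smooth $G$-manifold. Its boundary is $M$.
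\end{proof}

The next lemma is a standard transfer argument, which we carry out in homology.

\begin{lem}\label{lem:sylow}
Let $G$ be finite, with Sylow $2$-subgroup $S$. If all isotropy groups of a closed $G$-manifold $M$ are $2$-groups, then $M$ is cobordant to $G\times_SM'$ for some closed $S$-manifold $M'$.
\end{lem}

\begin{proof}
For a family $\mathcal F$ of subgroups, closed under conjugation and passage to subgroups, let $\NN_*^G[\mathcal F]$ denote cobordism with isotropy groups in $\mathcal F$. For a $G$-manifold $M'$ we have $G/S\times M'\cong G\times_SM'$. So it suffices to show that multiplication by $G/S$ is bijective on $\NN_*^G[\mathcal F]$ whenever $\mathcal F$ consists of $2$-groups.

By the exact sequence of a pair of families and the five lemma, it is enough to prove this for the relative groups $\NN_*^G[\mathcal F,\mathcal F']$, where $\mathcal F\setminus\mathcal F'$ is the conjugacy class of a single $2$-group $K$. We recall their description \cite{Stong}. Put $W=N_G(K)/K$. Taking the normal bundle of the $K$-fixed set identifies the relative group with the cobordism group of $N_G(K)$-bundles $\nu\to F$, where $F$ is a closed free $W$-manifold and $\nu^K=0$. Such bundles of rank $j$ are classified by maps from $F/W$ to a space $B_j$ over $BW$, so that
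$$
\NN_n^G[\mathcal F,\mathcal F']\cong\bigoplus_j\NN_{n-j}(B_j).
$$

Multiplication by $G/S$ replaces $F$ with $F\times(G/S)^K$. The set $(G/S)^K$ has odd cardinality, so $F/W$ is replaced with a covering of odd degree. This operation on $\NN_*(B_j)$ is $\NN_*$-linear and does not change fundamental classes in $H_*(B_j)$. By \cite[\S17]{CF}, singular manifolds whose fundamental classes form a basis of $H_*(B_j)$ form an $\NN_*$-basis of $\NN_*(B_j)$. Thus the operation takes a basis to a basis.
\end{proof}

\begin{proof}[Proof of Theorem 1$'$]
Let $M$ be a closed $G$-manifold of dimension $n\leq3$. Lemma \ref{lem:circle}, applied to the trivial line bundle, covers $n\leq1$, so let $n\in\{2,3\}$. By (i) we may assume that $M$ is connected. Dividing by the kernel, we may also assume that the action is effective.

\emph{Finite groups.} We use induction on the order of $G$. For the trivial group, $\NN_2$ is generated by the projective plane and $\NN_3=0$. A nontrivial $2$-group has a central involution, and Lemma \ref{lem:blow}(b) applies.

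Suppose that $G$ is not a $2$-group. At a fixed point, a nontrivial element of odd order acts as a rotation of a plane, and no line in that plane is invariant. If $n=2$, blow up all fixed points of all such elements. If $n=3$, their fixed sets form a finite collection of simple closed geodesics of an invariant metric. Distinct geodesics meet in finitely many points, with distinct tangent lines. After blowing up these points the fixed sets consist of the strict transforms, which are disjoint circles, and we blow up their union.

In both cases the nontrivial elements of odd order now have no fixed points, so all isotropy groups are $2$-groups. Lemma \ref{lem:blow}(a), Lemma \ref{lem:sylow}, the induction hypothesis for $S$ and (i) give $[M]\in\Alg_n^G$.

\emph{Groups of positive dimension.} If the identity component $G^0$ is transitive, apply (iii). Otherwise a principal orbit of $G^0$ is a circle or a surface. Since $G^0$ acts effectively on that orbit, it is $S^1$, $T^2$ or $SO(3)$. In the first case the involution of $G^0$ is central in $G$, and Lemma \ref{lem:blow}(b) applies. In the other two cases $n=3$ and $M/G^0$ is a circle or an interval. At an end of the interval, the quotient of the isotropy group by the principal one is a sphere.

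Let $G^0=T^2$. If $M/G^0$ is a circle, then $M$ is a principal $T^2$-bundle over it. A $G$-invariant connection, together with $G$-invariant metrics on the circle and on the Lie algebra of $T^2$, defines an invariant metric on $M$. Both $T^2$ and the horizontal flow act by isometries, so (iii) applies. If $M/G^0$ is an interval, each of the isotropy groups at its ends is $\Z_2$ or $S^1$. Their unique involutions $z_0$ and $z_1$ are permuted by $G$. Then $z_0$ (if $z_0=z_1$) or $z_0z_1$ (otherwise) is a central involution, and Lemma \ref{lem:blow}(b) applies.

Finally let $G^0=SO(3)$. If the principal orbits are projective planes, there are no other orbits. Assigning to a point the Lie algebra of its isotropy group and its orbit identifies $M$ with $\PP(\mathfrak{so}(3))\times M/G^0$, and Lemma \ref{lem:circle} applies. If the principal orbits are spheres, any other orbit has a neighbourhood $D^3$ or $(S^2\times[-1,1])/\{\pm1\}$. Hence the antipodal maps of the principal orbits extend to a smooth involution of $M$. On a principal orbit it exchanges the two points with a given isotropy group in $G^0$, so it commutes with $G$. Lemma \ref{lem:blow}(b) completes the proof of Theorem 1$'$, and with it that of Theorem \ref{thm:low}.
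\end{proof}

\section{Non-realizability up to cobordism in dimensions at least four}\label{sec:counter}

We first introduce the coverings to which the obstruction applies. Varieties over $\R$ may be reducible, and $c$ denotes complex conjugation.

\par
{\sc Definition:} Let a finite group $G$ act freely on a closed surface $P$. The \emph{class} of $P$ is the image $h(P)\in H_2(BG)$ of the fundamental class of $P/G$ under the classifying map of the covering $P\to P/G$.

\par
{\sc Definition:} The free $G$-surface $P$ is \emph{totally real} if it is equivariantly diffeomorphic to $Y(\R)$, where $Y$ is a smooth quasi-projective surface with a $G$-action, both defined over $\R$, such that $G$ acts freely on $Y(\C)/c$. The last condition says that $gy\neq y$ and $gy\neq\bar y$ for all $y\in Y(\C)$ and all $g\neq1$.
\par

\begin{thm}\label{thm:counter}
Let $G$ be the group of order $32$ given by
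$$
G=\langle a,b\mid a^8=b^4=1,\ bab^{-1}=a^5\rangle.
$$
For every $n\geq4$ there is a closed connected smooth $n$-manifold with an effective smooth $G$-action that is not realizable, even up to cobordism.
\end{thm}

The first of the next two lemmas holds for every finite group.

\begin{lem}\label{lem:tori}
If $P$ is totally real, then $h(P)$ is a sum of classes represented by maps of tori and Klein bottles to $BG$.
\end{lem}

\begin{proof}
Since $G$ acts freely on $Y(\C)$, the quotient $U=Y/G$ is a smooth quasi-projective surface over $\R$. A real point of $U$ is the orbit of a point $y$ with $\bar y=gy$ for some $g$, and this forces $g=1$. Hence $U(\R)$ is the closed surface $\Sigma=P/G$. Furthermore $Y(\C)/c\to U(\C)/c$ is a principal $G$-bundle extending $P\to\Sigma$. So the classifying map of $P$ extends over $U(\C)/c$, and it suffices to show that $\Sigma$ is homologous in $U(\C)/c$ to a union of tori and Klein bottles.

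By resolution of singularities, $U$ is a dense open subset of a smooth projective surface $\overline U$ over $\R$. The complement $D$ has dimension at most $1$, so $U(\R)$ is dense in the $2$-manifold $\overline U(\R)$. As $U(\R)$ is compact, we get $\overline U(\R)=\Sigma$ and $D(\R)=\emptyset$.

Choose a closed $c$-invariant tubular neighbourhood $T$ of $\Sigma$ in $U(\C)$. It is a $2$-disc bundle, and $c$ acts on its fibres by $-1$. Then
$$
Q=\big(\overline U(\C)\setminus\operatorname{int}T\big)/c
$$
is a compact smooth $4$-manifold whose boundary is a bundle of real projective lines over $\Sigma$. The compact set $\Delta=D(\C)/c$ lies in the interior of $Q$. Outside a finite subset $\Delta_0$ it is a smooth submanifold of dimension $2$.

Let $\lambda$ be the real line bundle on $Q$ associated with the double covering that defines $Q$. On each fibre of $\partial Q\to\Sigma$ it is the M\"obius bundle. Take a section of $\lambda$ that does not vanish on $\Delta_0$ and is transverse to zero on $Q$, on $\partial Q$ and on $\Delta\setminus\Delta_0$. Its zero set $B$ is a compact $3$-manifold with $\partial B=B\cap\partial Q$.

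A generic fibre of $\partial Q\to\Sigma$ meets $\partial B$ in an odd number of points. Hence the projection $\partial B\to\Sigma$ has odd degree over every component of $\Sigma$. The inclusion of $\partial B$ in $T/c$ is homotopic to this projection, so $\partial B$ is homologous to $\Sigma$ in $U(\C)/c$.

On the other hand, $B\cap\Delta$ is a closed $1$-dimensional submanifold of the interior of $B$. Remove an open tubular neighbourhood of it from $B$. What remains is a compact $3$-manifold in $U(\C)/c$, whose boundary consists of $\partial B$ and finitely many circle bundles over circles. These are tori and Klein bottles.
\end{proof}

From now on $G$ is the group of Theorem \ref{thm:counter}. Define $\alpha,\beta\in H^1(BG)=\operatorname{Hom}(G,\Z_2)$ by $\alpha(a^ib^j)=i$ and $\beta(a^ib^j)=j$ modulo $2$.

\begin{lem}\label{lem:group}
\mbox{}
\begin{enumerate}
\item[(a)] The elements $g\in G$ with $g^2=1$ form the central subgroup $H=\langle a^4,b^2\rangle\cong\Z_2\times\Z_2$.
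\item[(b)] The class $\alpha\beta\in H^2(BG)$ vanishes on every torus and every Klein bottle mapped to $BG$.
\item[(c)] There is a closed connected free $G$-surface $P_0$ with $\langle\alpha\beta,h(P_0)\rangle=1$.
\end{enumerate}
\end{lem}

\begin{proof}
The elements $a^2$ and $b^2$ are central, and
\begin{equation}\label{eq:group}
[a^ib^j,a^kb^l]=a^{4(il-jk)},\qquad
(a^ib^j)^2=\begin{cases}a^{2i}&\text{for $j$ even,}\\ a^{6i}b^2&\text{for $j$ odd.}\end{cases}
\end{equation}
Part (a) follows at once.

(b) A map of the torus to $BG$ is given by commuting elements $a^ib^j$ and $a^kb^l$. The value of $\alpha\beta$ on it is $il-jk$ modulo $2$, which is zero by \eqref{eq:group}.

View the Klein bottle as a circle bundle over a circle. A map to $BG$ is given by elements $f,g$ with $fgf^{-1}=g^{-1}$, where $g$ corresponds to the fibre. Then $g^{-2}$ is a commutator, so $g^2\in\langle a^4\rangle$. By \eqref{eq:group} this gives $\alpha(g)=\beta(g)=0$. Thus both classes are pulled back from the base circle, and their product is zero.

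(c) Let $\Sigma_0$ be the connected sum of a torus and a projective plane. The assignment $s\mapsto a$, $t\mapsto b$, $u\mapsto a^2$ defines a surjection
$$
\pi_1(\Sigma_0)=\langle s,t,u\mid[s,t]u^2=1\rangle\to G.
$$
Let $P_0\to\Sigma_0$ be the corresponding covering. Since $\alpha$ and $\beta$ vanish on $a^2$, their pullbacks to $\Sigma_0$ come from the standard basis of $H^1(T^2)$ under the collapsing map $\Sigma_0\to T^2$. This map has degree $1$ modulo $2$.
\end{proof}

Thus $h(P_0)$ is not the class of any totally real surface. It remains to make $P_0$ appear in the fixed point data of a closed $G$-manifold.

\begin{proof}[Proof of Theorem \ref{thm:counter}]
Let $\chi_1,\chi_2$ and $\chi_3=\chi_1\chi_2$ be the nontrivial real characters of $H$. Put $m=n-4$ and
$$
R=\chi_1\oplus\chi_2\oplus m\chi_3.
$$

\emph{A cobordism invariant.} Let $M$ be a compact $G$-manifold with an invariant metric. Let $F(M)$ be the union of the components of $M^H$ whose normal representation is $R$. It has codimension $n-2$, and it is $G$-invariant because $H$ is central. For $i=1,2$ the $\chi_i$-isotypic part of its normal bundle is a $G$-line bundle $L_i$. Define
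$$
P(M)=\{(x,v_1,v_2):\ x\in F(M),\ v_i\in(L_i)_x,\ |v_1|=|v_2|=1\}.
$$
Up to equivariant diffeomorphism this does not depend on the metric.

The action of $G$ on $P(M)$ is free. Indeed, a nontrivial isotropy group would contain an involution. By Lemma \ref{lem:group}(a) that involution lies in $H$, so it changes the sign of $v_1$ or of $v_2$.

If $M$ is closed of dimension $n$, then $P(M)$ is a closed surface, and we set
$$
\theta(M)=\langle\alpha\beta,h(P(M))\rangle\in\Z_2.
$$
If $W$ is a $G$-cobordism between $M$ and $M'$, then $P(W)$ is a free $G$-cobordism between $P(M)$ and $P(M')$. Hence $\theta$ is a homomorphism $\NN_n^G\to\Z_2$.

\emph{The invariant vanishes on algebraic $G$-manifolds.} Let $X\subset\Omega$ be an algebraic $G$-manifold of dimension $n$, with the induced metric. By Lemmas \ref{lem:tori} and \ref{lem:group}(b) it is enough to show that $P(X)$ is totally real.

Let $X'$ be the set of points at which the Zariski closure of $X$ in $\Omega\otimes\C$ is smooth of dimension $n$. It is a smooth quasi-projective $G$-variety defined over $\R$, with real locus $X$. The fixed locus $(X')^H$ is smooth, and its normal representation is constant along each component. Let $F'$ be the union of the components with normal representation $R\otimes\C$. This is a smooth $G$-invariant surface defined over $\R$, with real locus $F(X)$. For $i=1,2$ the $\chi_i$-isotypic part of $TX'|_{F'}$ is an algebraic line subbundle $L_i'\subset F'\times(\Omega\otimes\C)$, again $G$-invariant and defined over $\R$.

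Let $q$ be the complex quadratic form that extends the squared norm of $\Omega$, and put
$$
Y'=\{(x,v_1,v_2):\ x\in F',\ v_i\in(L_i')_x,\ q(v_1)=q(v_2)=1\}.
$$
This variety is \'etale over $F'$. It is therefore a smooth quasi-projective surface with a $G$-action over $\R$, and its real locus is $P(X)$. Let $Y\subset Y'$ be the Zariski open set of points with trivial isotropy group. It is $G$-invariant and defined over $\R$. Since $G$ acts freely on $P(X)$, we still have $Y(\R)=P(X)$.

Suppose that $y=(x,v_1,v_2)\in Y(\C)$ satisfies $\bar y=gy$. Conjugating gives $y=g\bar y=g^2y$, so $g^2=1$ and $g\in H$. It follows that $\bar x=gx=x$. Each $(L_i')_x$ is then the complexification of a real line in $\Omega$, and the only solutions of $q(v)=1$ on it are the two real unit vectors. So $y$ is real, $gy=y$, and $g=1$. Hence $P(X)$ is totally real and $\theta(X)=0$.

\emph{A manifold with nonzero invariant.} Let $\xi$ be the tautological line bundle over $\PP(m\chi_1\oplus\chi_2)$, and put
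$$
Z=\PP(\xi\oplus\chi_1\oplus1).
$$
This is a closed connected $H$-manifold of dimension $n-2$. For $n=4$ it is the projective plane $\PP(\chi_2\oplus\chi_1\oplus1)$.

The fixed set of the base consists of the point $\PP(\chi_2)$ and of $\PP(m\chi_1)$. Over the point $\PP(\chi_2)$ there are three fixed points, with tangent representations
$$
\chi_1\oplus\chi_2\oplus m\chi_3,\qquad\chi_1\oplus(m+1)\chi_3,\qquad\chi_2\oplus(m+1)\chi_3.
$$
At the fixed points over $\PP(m\chi_1)$ the character $\chi_2$ does not occur in the tangent space. So $F(Z)$, defined as above, consists of a single point $z_0$.

Let $M=(P_0\times Z)/H$, where $H$ acts diagonally. As $H$ is central, the formula $g[p,z]=[gp,z]$ defines a smooth $G$-action. The closed connected $n$-manifold $M$ is a bundle over $P_0/H$ with fibre $Z$. The group $G/H$ acts freely on the base, and $H$ acts on each fibre as it does on $Z$. In particular the action is effective, and $F(M)=(P_0/H)\times\{z_0\}$.

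The group $H$ acts simply transitively on the four pairs of unit vectors in $\chi_1$ and $\chi_2$. Therefore $P(M)\cong P_0$ as a $G$-manifold, and $\theta(M)=1$ by Lemma \ref{lem:group}(c). So $M$ is not cobordant to any algebraic $G$-manifold.
\end{proof}

Restricting to connected groups does not save the conjecture.

\begin{cor}
For some $N$ there is a closed smooth $SO(N)$-manifold that is not realizable.
\end{cor}

\begin{proof}
By Frucht's theorem \cite{Frucht}, $G$ is the automorphism group of a finite connected simple graph. Let $L$ be a product of copies of $SO(3)$ indexed by the vertices, and let $V_i$ be the standard representation of the $i$th factor. Put $E=\bigoplus V_i\otimes V_j$, the sum running over the edges $\{i,j\}$. Then $L\subset SO(E)$. Let $K$ be the normalizer of $L$ in $SO(E)$.

The summands of $E$ are absolutely irreducible and pairwise non-isomorphic, so the centralizer of $L$ is finite. Since $\operatorname{Out}(L)$ is finite too, $L$ is the identity component of $K$. An element of $K$ permutes the factors of $L$ and the summands of $E$, which defines a homomorphism $K\to G$. It is onto: every automorphism of the graph is induced by an orthogonal map of $E$, and the determinant can be corrected by a change of sign on one $9$-dimensional summand.

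Let $K$ act through $G$ on a manifold $M$ given by Theorem \ref{thm:counter}, and put $\tilde M=SO(E)\times_KM$. If $L$ fixes a point $[k,x]$, then $k^{-1}Lk\subset K$, so $k^{-1}Lk=L$ and $k\in K$. Thus $\tilde M^L=M$.

Suppose that $X\subset\Omega$ realizes $\tilde M$. The fixed locus of a reductive group on a smooth complex variety is smooth, so $X^L$ is a nonsingular algebraic set. It lies in the subspace of $\Omega$ fixed by the kernel of $K\to G$, and that subspace is a representation of $G$. So $X^L$ realizes the $G$-manifold $M$, a contradiction.
\end{proof}

{\sc Remark:} In \cite{DMS} one also asks for an algebraic model on which all $G$-vector bundles are strongly algebraic, that is, induced by equivariant regular maps to Grassmannians of representations. This fails already for the surface $P_0/H$, on which $G$ acts with kernel $H$. If the bundle $L_1\oplus L_2\oplus1$ were strongly algebraic on some model, its projectivization would realize the $4$-manifold constructed above.

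\begin{thebibliography}{99}

\bibitem{ASSU} A. \'Angel, E. Samperton, C. Segovia, B. Uribe, \emph{Oriented and unitary equivariant bordism of surfaces}, Algebr. Geom. Topol. 24 (2024).

\bibitem{BCR} J. Bochnak, M. Coste, M.-F. Roy, \emph{Real algebraic geometry}, Springer, 1998.

\bibitem{Bogomolov} F. A. Bogomolov, \emph{The Brauer group of quotient spaces by linear group actions}, Math. USSR-Izv. 30 (1988).

\bibitem{CS} J.-H. Cho, D. Y. Suh, \emph{Algebraic realization problems for low dimensional $G$ manifolds}, Topology Appl. 78 (1997).

\bibitem{CF} P. E. Conner, E. E. Floyd, \emph{Differentiable periodic maps}, Springer, 1964.

\bibitem{COS} O. Cruz, G. Ortega, C. Segovia, \emph{Extending free actions of finite groups on unoriented surfaces}, preprint, 2023.

\bibitem{DFG} K. H. Dovermann, D. J. Flores, V. Giambalvo, \emph{Algebraic realization of actions of some finite groups}, Manuscripta Math. 165 (2021).

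\bibitem{DM} K. H. Dovermann, M. Masuda, \emph{Algebraic realization of manifolds with group actions}, Adv. Math. 113 (1995).

\bibitem{DMS} K. H. Dovermann, M. Masuda, D. Y. Suh, \emph{Algebraic realization of equivariant vector bundles}, J. Reine Angew. Math. 448 (1994).

\bibitem{Frucht} R. Frucht, \emph{Herstellung von Graphen mit vorgegebener abstrakter Gruppe}, Compositio Math. 6 (1939).

\bibitem{GST} M. Grant, A. Sz\H ucs, T. Terpai, \emph{Realizing homology classes up to cobordism}, arXiv:1602.05759.

\bibitem{KM} S. S. Kim, M. Masuda, \emph{Topological characterization of nonsingular real algebraic $G$-surfaces}, Topology Appl. 57 (1994).

\bibitem{Nash} J. Nash, \emph{Real algebraic manifolds}, Ann. of Math. 56 (1952).

\bibitem{Samperton} E. Samperton, \emph{Free actions on surfaces that do not extend to arbitrary actions on $3$-manifolds}, C. R. Math. Acad. Sci. Paris 360 (2022).

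\bibitem{Stong} R. E. Stong, \emph{Unoriented bordism and actions of finite groups}, Mem. Amer. Math. Soc. 103 (1970).

\bibitem{Tognoli} A. Tognoli, \emph{Su una congettura di Nash}, Ann. Scuola Norm. Sup. Pisa 27 (1973).

\bibitem{Wasserman} A. G. Wasserman, \emph{Simplifying group actions}, Topology Appl. 75 (1997).

\end{thebibliography}

\end{document}
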